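\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\capa}{\mathrm{cap}}
\newcommand{\Capa}{\mathrm{Cap}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}\,}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Regular compact subsets]{Regular compact subsets in pluripotential theory and in nonlinear potential theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

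\begin{abstract}
Let $K\subset\C^n$ be a compact set which is not pluripolar. We prove that one can remove from $K$ a set of arbitrarily small Monge--Amp\`ere capacity so that what remains is compact and locally regular at each of its points. In particular, $K$ has a compact subset whose Siciak extremal function is continuous. For $n=1$ this is Ancona's solution of a conjecture of Choquet. We also prove the corresponding statement for the Bessel capacities $\Capa_{\alpha,p}$ with $\alpha p<N$, and hence for boundary regularity of the $p$-Laplacian and of fractional $p$-Laplace type operators. Both results come from a monotone iteration for an equation with measure data and a threshold source term.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\C^n$ be a bounded hyperconvex domain, for instance a ball, and let $K\subset\Omega$ be compact. We ask whether $K$ can be made regular by discarding a small part of it. Regularity refers to the Siciak extremal function
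\[
V_K(z)=\sup\{u(z):\ u\in\PSH(\C^n),\ u\le 0\text{ on }K,\ u\le\log^+|\cdot|+O(1)\}
\]
and to its upper semicontinuous regularization $V_K^*$. Smallness refers to the Bedford--Taylor capacity of a Borel set $E\subset\Omega$,
\[
\capa(E,\Omega)=\sup\Big\{\int_E(dd^cu)^n:\ u\in\PSH(\Omega),\ -1\le u\le0\Big\}.
\]

For $n=1$, and more generally in classical potential theory in $\R^N$, the irregular points of a compact set form a polar set. One can therefore cover them by an open set of small capacity. However, removing this open set may create new irregular points, and so may every later removal. Choquet conjectured that a regular compact subset exists nevertheless. Ancona \cite{An} proved this, with a removed set of arbitrarily small capacity.

For $n\ge2$, Bedford and Taylor \cite{BT1} showed that the irregular points form a pluripolar set. Regular and locally regular sets are the natural setting for polynomial approximation in several variables (see \cite{Si,Kl}). The usual criteria for regularity are geometric, and they give no information on the subsets of a general compact set. To the best of our knowledge, it has remained open in every dimension $n\ge2$ whether a non-pluripolar compact set must contain a nonempty regular one. Two linear tools are not at hand. One is Wiener's criterion. The other is the fact that a measure dominated by a measure with continuous potential has itself a continuous potential. Its Monge--Amp\`ere counterpart is Ko\l odziej's continuous subsolution problem (see \cite{CZ}), which our argument avoids.

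The same question arises in nonlinear potential theory. Let $p>1$ and $0<\alpha p<N$, and let $\Capa_{\alpha,p}$ be the Bessel capacity in $\R^N$. A set $E$ is \emph{thick} at $x$ if
\begin{equation}\label{wiener}
\int_0^1\Big(\frac{\Capa_{\alpha,p}(E\cap B_t(x))}{t^{N-\alpha p}}\Big)^{\frac1{p-1}}\frac{\dd t}{t}=\infty .
\end{equation}
Hedberg and Wolff \cite{HW} proved that every set is thick at all of its points outside a set of capacity zero. For $\alpha=1$, thickness of the complement characterizes the regular boundary points for the $p$-Laplacian, by the work of Maz'ya \cite{Ma} and of Kilpel\"ainen and Mal\'y \cite{KM}. For $0<\alpha<1$, Kim, Lee and Lee \cite{KLL} obtained the Wiener criterion for the operators
\begin{equation}\label{nonlocal}
\mathcal Lu(x)=\mathrm{P.V.}\int_{\R^N}|u(x)-u(y)|^{p-2}(u(x)-u(y))\,k(x,y)\dd y,
\end{equation}
where $k$ is measurable, symmetric and comparable to $|x-y|^{-N-\alpha p}$. See \cite{BBK} for recent work on capacities and fine continuity in this setting. We do not know of a version of Ancona's theorem for $p\ne2$.

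Our aim is to prove Ancona's theorem in both theories. We first fix the terminology in the complex case.

\begin{definition}
A compact set $F\subset\C^n$ is \emph{regular} if $V_F^*=0$ on $F$. It is \emph{locally regular} if $V^*_{F\cap\overline{B_R(x)}}(x)=0$ for every $x\in F$ and every $R>0$.
\end{definition}

\noindent A locally regular set is regular, and a nonempty compact set $F$ is regular exactly when $V_F$ is continuous on $\C^n$ \cite[Chapter 5]{Kl}. The main result is the following.

\begin{theorem}\label{main}
Let $\Omega\subset\C^n$ be a bounded hyperconvex domain, let $K\subset\Omega$ be compact and let $\eps>0$. Then there is a locally regular compact set $F\subset K$ such that
\[
\capa(K\setminus F,\Omega)<\eps .
\]
In particular, every non-pluripolar compact subset of $\C^n$ contains a nonempty compact set $F$ for which $V_F$ is continuous.
\end{theorem}

\begin{corollary}\label{cormain}
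Let $\Omega\subset\C^n$ be a bounded hyperconvex domain.

(i) Every compact $K\subset\Omega$ is the union of a pluripolar set and of an increasing sequence of locally regular compact sets.

(ii) If $E\Subset\Omega$ is a Borel set, then $\capa(E,\Omega)$ is the supremum of $\int_\Omega(dd^cu)^n$ over all $u\in\PSH(\Omega)\cap C(\overline\Omega)$ such that $-1\le u\le 0$, $u=0$ on $\partial\Omega$ and $\supp(dd^cu)^n\subset E$.
\end{corollary}

\noindent Thus every non-pluripolar Borel set carries a nonzero measure with a continuous Monge--Amp\`ere potential. In the real setting we obtain the next two statements.

\begin{theorem}\label{bessel}
Let $p>1$ and $0<\alpha p<N$. For every compact $K\subset\R^N$ and every $\eps>0$ there is a compact $F\subset K$ which is thick at each of its points and satisfies $\Capa_{\alpha,p}(K\setminus F)<\eps$.
\end{theorem}

\begin{corollary}\label{corpde}
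Let $0<\alpha\le1$ and $1<p<N/\alpha$. Let $D\subset\R^N$ be open and bounded, and let $\eps>0$. Then there is a bounded open set $D'\supset D$ with $\Capa_{\alpha,p}(D'\setminus D)<\eps$ such that every point of $\partial D'$ is regular for the Dirichlet problem. This refers to the $p$-Laplacian if $\alpha=1$, and to all operators \eqref{nonlocal} at once if $\alpha<1$.
\end{corollary}

Our construction resembles the method by which Gkikas \cite{Gk}, following Phuc and Verbitsky \cite{PV}, solves $\mathcal Lu=u^\kappa+\tau$ for a measure $\tau$. There the operator is replaced by the Wolff potential, and the solution is produced by a monotone iteration which a capacity condition keeps from blowing up. We apply a monotone iteration to source terms of threshold type, namely to
\begin{equation}\label{threshold}
\nu=\one_{\{U_r[\nu]\ge c\}}\,\mu
\qquad\text{and}\qquad
(dd^cv)^n=\one_{\{v*\rho_r\le-1/4\}}\,\mu .
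\end{equation}
Here $\mu$ is an equilibrium measure of $K$, $U_r$ is a Wolff potential from which the scales below $r$ are omitted, and $\rho_r$ is a mollifier. The part of $K$ on which the source is active is compact, and the potential it generates has a definite size at \emph{every} one of its points. Our iteration removes mass, so the danger is a collapse to the zero solution.

The collapse is prevented by an energy estimate. It is modelled on the elementary proof that a graph has a subgraph whose minimum degree is at least half the average degree of the graph \cite[Section 1.2]{Di}. For Wolff potentials this estimate is short. For the Monge--Amp\`ere operator we have to use the true potentials, and the mollified potential is not the derivative of the energy. Proposition \ref{pieces} controls the resulting error.

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{secpot} collects the properties of the potentials that we use. In Section \ref{secwolff} we solve the first problem in \eqref{threshold} and prove Theorem \ref{bessel} and Corollary \ref{corpde}. In Section \ref{secma} we solve the second one and prove Theorem \ref{main} and Corollary \ref{cormain}. Section \ref{secma} depends only on Subsection \ref{subma}.

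\section{Potentials with measure data}\label{secpot}

Throughout, $\mu_A$ denotes the restriction of a measure $\mu$ to a Borel set $A$.

\subsection{Wolff potentials and a priori estimates}

Let $p>1$, $0<\alpha p<N$ and $p'=\frac p{p-1}$. We write $\Capa=\Capa_{\alpha,p}$, and $G_\alpha$ for the Bessel kernel. In this subsection and in Section \ref{secwolff}, $C$ depends only on $N,\alpha,p$. The truncated Wolff potential of a measure $\nu\ge0$ is
\[
W^R[\nu](x)=\int_0^R\Big(\frac{\nu(B_t(x))}{t^{N-\alpha p}}\Big)^{\frac1{p-1}}\frac{\dd t}t .
\]
We recall the dual formula for the capacity of a compact set $E$, and Wolff's inequality \cite[Sections 2.5 and 4.5]{AH}:
\begin{gather}
\Capa(E)^{1/p}=\sup\{\nu(E):\ \supp\nu\subset E,\ \|G_\alpha*\nu\|_{L^{p'}}\le1\},\label{dual}\\
\|G_\alpha*\nu\|_{L^{p'}}^{p'}\approx\int W^R[\nu]\dd\nu .\label{wolff}
\end{gather}
The constants in \eqref{wolff} depend on $N,\alpha,p$ and $R$.

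We need a variant of $W^R$ which is the derivative of an energy. Fix $R\in(0,1]$, let $\zeta(x)=\min\{1,(2-|x|)_+\}$, and set
\[
\widehat\nu(y,t)=\int\zeta\Big(\frac{x-y}t\Big)\dd\nu(x),\qquad
\dd\lambda=t^{-\frac{N-\alpha p}{p-1}-N-1}\dd y\dd t .
\]
For $0\le r<R$ define
\begin{gather*}
U_r[\nu](x)=\int_{\R^N\times(r,R)}\zeta\Big(\frac{x-y}t\Big)\,\widehat\nu(y,t)^{\frac1{p-1}}\dd\lambda,\\
J_r(\nu)=\int U_r[\nu]\dd\nu=\int_{\R^N\times(r,R)}\widehat\nu^{\,p'}\dd\lambda .
\end{gather*}
We have $\widehat\nu(y,t)\ge\nu(B_{t/2}(x))$ if $|x-y|\le t/2$, and $\widehat\nu(y,t)\le\nu(B_{4t}(x))$ if $|x-y|\le2t$. Therefore
\begin{equation}\label{compare}
W^{R/2}[\nu]\le C\,U_0[\nu],\qquad
U_r[\nu](x)\le C\int_{4r}^{4R}\Big(\frac{\nu(B_t(x))}{t^{N-\alpha p}}\Big)^{\frac1{p-1}}\frac{\dd t}t .
\end{equation}
If $r>0$ and $\mu$ is finite, then $U_r[\mu]$ is continuous. Moreover, for Borel sets $A'\subset A$,
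\begin{equation}\label{unif}
0\le U_r[\mu_A]-U_r[\mu_{A'}]\to0\quad\text{uniformly on $\R^N$ as }\mu(A\setminus A')\to0,
\end{equation}
because $s\mapsto s^{1/(p-1)}$ is uniformly continuous on $[0,\mu(\R^N)]$.

\begin{lemma}\label{equil}
Let $K\subset\R^N$ be compact and $R\in(0,1]$. There is a finite measure $\mu$ carried by $K$ with the following properties.

(i) $U_0[\mu]\le1$ on $\supp\mu$, $J_0(\mu)=\mu(K)$, and $U_0[\mu]\ge1$ on $K$ outside a set of capacity zero.

(ii) $\mu(E)\le C\,\Capa(E)$ for every Borel set $E$ with $\diam E\le8R$.
\end{lemma}

\begin{proof}
Consider the $L^p$-capacity associated with the kernel $\zeta((x-y)/t)$ on the measure space $(\R^N\times(0,R),\lambda)$, as in \cite[Section 2.3]{AH}. Its nonlinear potential is $U_0$. By its dual formula and \eqref{dual}--\eqref{compare}, it has the same compact null sets as $\Capa$. Let $\mu$ be the capacitary measure of $K$ for this capacity. Then (i) is the general equilibrium theorem \cite[Section 2.5]{AH}. Note that the exceptional set is $\sigma$-compact, since $U_0[\mu]$ is lower semicontinuous.

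For (ii) we may assume that $E$ is compact. Let $\nu=\mu_E$. By (i) and \eqref{compare}, $W^{R/2}[\nu]\le C$ on $\supp\nu$. Hence $\nu(B_{R/4}(x))\le CR^{N-\alpha p}$ for $x\in\supp\nu$. A bounded number of these balls covers $\supp\nu$, so $\nu(E)\le CR^{N-\alpha p}$. Since $\alpha p<N$, it follows that $W^1[\nu]\le C$ on $\supp\nu$. Now \eqref{dual} and \eqref{wolff} with $R=1$ give
\[
\nu(E)\le\Capa(E)^{1/p}\|G_\alpha*\nu\|_{L^{p'}}\le C\,\Capa(E)^{1/p}\nu(E)^{1/p'},
\]
which is (ii).
\end{proof}

\subsection{Monge--Amp\`ere potentials and their main properties}\label{subma}

Let $\Omega\subset\C^n$ be a bounded hyperconvex domain. We denote by $\mathcal E_0(\Omega)$ the convex cone of bounded plurisubharmonic (psh) functions which tend to $0$ at $\partial\Omega$ and have finite Monge--Amp\`ere mass. The abbreviation q.e.\ means outside a pluripolar set. We use the following known facts. For (P1)--(P4) see \cite{BT1,BT2,Kl,GZ}.

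\begin{itemize}
\item[(P1)] If $u,v$ are locally bounded and psh, then $(dd^cu)^n$ vanishes on pluripolar sets, and $(dd^c\max\{u,v\})^n=(dd^cu)^n$ on $\{u>v\}$. If uniformly bounded psh functions $u_j$ converge in $L^1_{loc}$ to a psh function $u$, then $\limsup u_j=u$ q.e.

\item[(P2)] The capacity $\capa(\cdot,\Omega)$ is countably subadditive and inner regular. A Borel set $E\Subset\Omega$ is pluripolar if and only if $\capa(E,\Omega)=0$. In that case it has open neighbourhoods of arbitrarily small capacity.

\item[(P3)] For a Borel set $E\Subset\Omega$ there is a largest nonpositive psh function $h_{E,\Omega}$ on $\Omega$ with $h_{E,\Omega}\le-1$ q.e.\ on $E$, the regularized relative extremal function. It lies in $\mathcal E_0(\Omega)$, it is at least $-1$, and its Monge--Amp\`ere measure has total mass $\capa(E,\Omega)$. If $E$ is compact, this measure is carried by $E$.

\item[(P4)] Let $u,v\in\mathcal E_0(\Omega)$. Then $(dd^c(u+v))^n\ge(dd^cu)^n+(dd^cv)^n$. If $(dd^cu)^n\le(dd^cv)^n$, or if $v\le u$ almost everywhere with respect to $(dd^cu)^n$, then $v\le u$ in $\Omega$.

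\item[(P5)] (Ko\l odziej \cite{Ko}) If $B$ is a ball, $u\in\mathcal E_0(B)$ and $0\le\nu\le(dd^cu)^n$, then $\nu=(dd^cv)^n$ for some $v\in\mathcal E_0(B)$.

\item[(P6)] For $u,v\in\mathcal E_0(\Omega)$,
\begin{gather}
\int_\Omega(-u)(dd^cv)^n\le\frac1{n+1}\int_\Omega(-u)(dd^cu)^n+\frac n{n+1}\int_\Omega(-v)(dd^cv)^n,\label{young}\\
\|v\|_{L^1(\Omega)}\le C_\Omega\Big(\int_\Omega(dd^cv)^n\Big)^{1/n}.\label{blocki}
\end{gather}
The first inequality follows from the H\"older inequality for the energy of Cegrell and Persson \cite{CP}. The second follows from B\l ocki's estimate \cite{Bl}.
\end{itemize}

Let $\rho_r$ be a standard radial mollifier supported in $B_r(0)$. If $v$ is psh, then $v*\rho_r$ is smooth and psh, and it decreases to $v$ as $r\downarrow0$.

For the rest of this subsection we fix a ball $B$ and a non-pluripolar compact set $K\subset B$, and we put
\[
h=h_{K,B},\qquad\mu=(dd^ch)^n .
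\]
Thus $\mu$ is carried by $K$, it has no atoms, and $h=-1$ $\mu$-almost everywhere. For a Borel set $A\subset K$, let $v_A\in\mathcal E_0(B)$ be the solution of $(dd^cv_A)^n=\mu_A$. It exists by (P5) and is unique by (P4). Its energy is
\[
I(A)=\int_A(-v_A)\dd\mu .
\]
By (P4), $-1\le h=v_K\le v_A\le0$, and
\begin{equation}\label{order}
0\le v_{A'}-v_A\le-v_{A\setminus A'}\qquad\text{whenever }A'\subset A .
\end{equation}
In particular $I(A)\le\mu(A)$ and $I(K)=\mu(K)$.

The first lemma is a consequence of an argument of Cegrell \cite[Lemma 5.2]{Ce}, which we include.

\begin{lemma}\label{modulus}
For $0<r<\dist(K,\partial B)$ let
\[
\omega(r)=\sup\Big\{\int_K(v*\rho_r-v)\dd\mu:\ v\in\PSH(B),\ -1\le v\le0\Big\}.
\]
Then $\omega(r)\to0$ as $r\to0$.
\end{lemma}

\begin{proof}
Let $r_j\to0$, and let $v_j$ be psh with $-1\le v_j\le 0$. After passing to a subsequence, $v_j$ converges in $L^1_{loc}$ to a psh function $v$, and then so does $v_j*\rho_{r_j}$. It therefore suffices to show that $\int u_j\dd\mu\to\int v\dd\mu$ whenever the $u_j$ are uniformly bounded, psh, and converge to $v$ in $L^1$ on a neighbourhood of $K$.

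Let $f$ be a weak limit in $L^2(\mu)$ of a subsequence of $(u_j)$. By Mazur's lemma, there are convex combinations $s_j$ of $u_j,u_{j+1},\dots$ which converge to $f$ $\mu$-almost everywhere. The $s_j$ are psh and converge to $v$ in $L^1$ near $K$. By (P1), $f=v$ $\mu$-almost everywhere. Hence $u_j\to v$ weakly in $L^2(\mu)$.
\end{proof}

The next result says that the sum of the energies of small pieces of $\mu$ is small, whatever their shape. The proof uses integration by parts as in \cite{Bl}. Related comparisons with a mollified potential appear in the work on the subsolution problem, see \cite{CZ}.

\begin{proposition}\label{pieces}
For every $\sigma>0$ there is $m>0$ such that
\[
\sum_{i=1}^MI(D_i)\le\sigma
\]
for all pairwise disjoint Borel sets $D_1,\dots,D_M\subset K$ with $\mu(D_i)\le m$ for each $i$.
\end{proposition}

\begin{proof}
Fix $\tau\in(0,1)$ and a ball $B'\Subset B$ which contains $K$ and the closure of $\{h<-\tau\}$. Let $D\subset K$ be a Borel set, and put
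\[
v=v_D,\qquad \phi=(-v-\tau)_+ .
\]
Since $v\ge h$, the function $\phi$ has compact support in $B'$, and $0\le\phi\le1$.

\medskip
\noindent\textbf{Step 1.} Let $T=dd^cu_1\wedge\dots\wedge dd^cu_{n-1}$, where the $u_i$ are bounded and psh in $B'$. Let $f$ be a difference of bounded psh functions in $B'$ with $-a\le f\le0$. We claim that
\begin{equation}\label{ibp}
\int\phi^k\,dd^cf\wedge T\le ka\int\phi^{k-1}\,dd^cv\wedge T\qquad\text{for every integer }k\ge2 .
\end{equation}
Suppose first that $v$, $f$ and the $u_i$ are smooth. The function $s\mapsto(-s-\tau)_+^k$ is convex, so $dd^c\phi^k\ge-k\phi^{k-1}dd^cv$. By Stokes' theorem the left-hand side of \eqref{ibp} equals $\int f\,dd^c\phi^k\wedge T$, and the claim follows from $-a\le f\le0$.

In general, we convolve $v$, $f$ and the $u_i$ with $\rho_s$. This preserves the bounds on $f$ and does not enlarge the support of $\phi$. We then let $s\downarrow0$ and apply the Bedford--Taylor convergence theorem for decreasing sequences \cite{BT1}.

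\medskip
\noindent\textbf{Step 2.} Let $\eta=\tau^{n+1}/(n\,(n+1)!)$. Choose $t<\dist(B',\partial B)$ so small that $w=h*\rho_t$ satisfies
\[
\mu(K\setminus S)\le\tau,\qquad\text{where } S=\{x\in K:\ h(x)>w(x)-\eta\}.
\]
This is possible because $h*\rho_t\downarrow h$. Note that $w$ and $S$ do not depend on $D$. Put $g=\max\{h,w-\eta\}$ in $B'$. Then $g$ and $w$ take values in $[-1,0]$, and $-\eta\le g-w\le0$. By (P1), $\mu_S\le(dd^cg)^n$. We write
\[
(dd^cg)^n-(dd^cw)^n=\sum_{j=0}^{n-1}dd^c(g-w)\wedge T_j,\qquad T_j=(dd^cg)^j\wedge(dd^cw)^{n-1-j}.
\]
Apply \eqref{ibp} first with $k=n+1$, $f=g-w$ and $a=\eta$. Then apply it with $k=n,\dots,2$ and $a=1$, taking $f=g$ or $f=w$, so as to replace the factors of $T_j$ one at a time by $dd^cv$. This gives
\begin{align*}
\int\phi^{n+1}dd^c(g-w)\wedge T_j&\le(n+1)\,\eta\int\phi^n\,dd^cv\wedge T_j\\
&\le(n+1)!\,\eta\int\phi\,(dd^cv)^n\le(n+1)!\,\eta\,\mu(D).
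\end{align*}

The form $(dd^cw)^n$ has bounded density on $B'$. Every nonpositive psh function on $B$ satisfies $\|v\|_{L^{n+1}(B')}\le C(B',B)\|v\|_{L^1(B)}$ (see \cite[Chapter 1]{GZ}). Together with \eqref{blocki}, this yields
\[
\int\phi^{n+1}(dd^cw)^n\le C_1\,\mu(D)^{1+\frac1n},
\]
where $C_1$ does not depend on $D$. Adding these estimates, we obtain
\begin{equation}\label{phi}
\int_S\phi^{n+1}\dd\mu\le\big(\tau^{n+1}+C_1\,\mu(D)^{1/n}\big)\,\mu(D).
\end{equation}

\medskip
\noindent\textbf{Step 3.} Choose $m>0$ with $C_1m^{1/n}\le\tau^{n+1}$, and let $\mu(D)\le m$. We have $-v\le1$ and $-v\le2\tau+\tau^{-n}\phi^{n+1}$. Using the first bound on $D\setminus S$, and the second one together with \eqref{phi} on $D\cap S$, we find
\[
I(D)\le\mu(D\setminus S)+4\tau\,\mu(D).
\]
Summing over the disjoint sets $D_i$ gives $\sum_iI(D_i)\le\tau+4\tau\mu(K)$. This is at most $\sigma$ if $\tau$ was chosen small enough.
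\end{proof}

\section{Wolff potentials with threshold nonlinearities}\label{secwolff}

\subsection{The threshold problem}

The following proposition gives a uniform contribution to the integral \eqref{wiener} from arbitrarily small scales. This contribution survives any further removal of small enough capacity.

\begin{proposition}\label{keywolff}
There is $c_0=c_0(N,\alpha,p)>0$ with the following property. Let $K\subset\R^N$ be compact, $R\in(0,1]$ and $\eps>0$. Then there are a compact set $F\subset K$ and $\delta>0$ such that $\Capa(K\setminus F)<\eps$ and
\[
\int_0^{4R}\Big(\frac{\Capa(F'\cap B_t(x))}{t^{N-\alpha p}}\Big)^{\frac1{p-1}}\frac{\dd t}t\ge c_0\qquad\text{for all }x\in F,
\]
whenever $F'\subset F$ is compact and $\Capa(F\setminus F')<\delta$.
\end{proposition}

\begin{proof}
Let $\mu$ be given by Lemma \ref{equil}, let $c=\frac1{2p'}$, and let $0<r<R$.

\medskip
\noindent\textbf{Step 1: the iteration.} Define
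\[
A_0=K,\qquad A_{j+1}=\{x\in K:\ U_r[\mu_{A_j}](x)\ge c\}.
\]
These sets are compact, and they decrease by induction. Let $F=F(r)$ be their intersection. By \eqref{unif},
\begin{equation}\label{fixw}
F=\{x\in K:\ U_r[\mu_F](x)\ge c\}.
\end{equation}
Thus $\nu=\mu_F$ solves the first problem in \eqref{threshold}.

\medskip
\noindent\textbf{Step 2: little mass is lost.} For $a\ge b\ge0$ we have $a^{p'}-b^{p'}\le p'a^{p'-1}(a-b)$. Hence, by Fubini's theorem,
\[
J_r(\mu_{A_j})-J_r(\mu_{A_{j+1}})\le p'\int_{A_j\setminus A_{j+1}}U_r[\mu_{A_j}]\dd\mu\le\frac12\,\mu(A_j\setminus A_{j+1}).
\]
Summing over $j$ gives $J_r(\mu)-J_r(\mu_F)\le\frac12\mu(K\setminus F)$. By Lemma \ref{equil}(i), $J_r(\mu_F)\le\mu(F)$, and $J_r(\mu)\uparrow\mu(K)$ as $r\downarrow0$. Therefore
\begin{equation}\label{massw}
\mu(K\setminus F)\le2\big(\mu(K)-J_r(\mu)\big)\to0\qquad\text{as }r\to0 .
\end{equation}

\medskip
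\noindent\textbf{Step 3: little capacity is lost.} The set $\{x\in K: U_0[\mu](x)\le c\}$ has capacity zero, so it lies in an open set $G$ with $\Capa(G)<\eps$. The continuous functions $U_t[\mu]$ increase to $U_0[\mu]$ as $t\downarrow 0$. By compactness, there is $t\in(0,R)$ with $U_t[\mu]>c$ on $K\setminus G$. By \eqref{unif} and \eqref{massw}, for $r<t$ small enough,
\[
U_r[\mu_F]\ge U_t[\mu_F]\ge c\quad\text{on }K\setminus G .
\]
We fix such an $r$. Then $K\setminus F\subset G$ by \eqref{fixw}.

\medskip
\noindent\textbf{Step 4: stability.} Cover $K$ by finitely many Borel sets of diameter at most $8R$. Lemma \ref{equil}(ii) then shows that $\mu(F\setminus F')$ is small when $\Capa(F\setminus F')$ is small. By \eqref{unif} and \eqref{fixw}, there is $\delta>0$ such that $U_r[\mu_{F'}]\ge c/2$ on $F$ whenever $\Capa(F\setminus F')<\delta$. For $t\le4R$, Lemma \ref{equil}(ii) also gives $\mu_{F'}(B_t(x))\le C\,\Capa(F'\cap B_t(x))$. The second inequality in \eqref{compare} completes the proof.
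\end{proof}

\subsection{Thick subsets: Proof of Theorem \ref{bessel} and Corollary \ref{corpde}}

\begin{proof}[\textbf{Proof of Theorem \ref{bessel}}]
Set $K_0=K$. For $k\ge1$, apply Proposition \ref{keywolff} to $K_{k-1}$ with $R=2^{-k}$ and with
\[
\eps_k=2^{-k}\min\{\eps,\delta_1,\dots,\delta_{k-1}\}
\]
in place of $\eps$. Call the resulting set $K_k$ and the resulting number $\delta_k$. Let $F=\bigcap_kK_k$. By subadditivity, $\Capa(K\setminus F)<\eps$ and $\Capa(K_k\setminus F)<\delta_k$ for every $k$. Hence, for $x\in F$, the integrand in \eqref{wiener} with $E=F$ has integral at least $c_0$ over $(0,2^{2-k})$ for every $k$. This is impossible if the integral converges.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{corpde}}]
Take a ball $B\supset\overline D$, apply Theorem \ref{bessel} to $K=\overline B\setminus D$, and put $D'=B\setminus F$. Then $D\subset D'$ and $D'\setminus D\subset K\setminus F$. Every point of $\partial D'$ lies in $F$ or on $\partial B$, so $\R^N\setminus D'$ is thick there.

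The Wiener criteria of \cite{Ma,KM,KLL} state that $x\in\partial D'$ is regular if the integral \eqref{wiener} diverges when the Bessel capacity is replaced by the $W^{\alpha,p}$-capacity of $\overline{B_t(x)}\setminus D'$ relative to $B_{2t}(x)$. For $t\le1$ the latter capacity dominates a constant multiple of the former. This follows from Poincar\'e's inequality and the equivalence of the Sobolev and Bessel capacities \cite[Sections 2.2 and 4.4]{AH}. Hence $x$ is regular.
\end{proof}

\section{Monge--Amp\`ere equations with threshold nonlinearities}\label{secma}

In this section $\Omega\subset\C^n$ is a bounded hyperconvex domain.

\subsection{The threshold problem}

The counterpart of Proposition \ref{keywolff} reads as follows.

\begin{proposition}\label{keyma}
Let $B\subset\Omega$ be a ball, let $K\subset B$ be compact and let $\eps>0$. Then there are a compact set $F\subset K$ and $\delta>0$ such that $\capa(K\setminus F,\Omega)<\eps$ and
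\[
h_{F',B}(x)\le-\frac18\qquad\text{for all }x\in F,
\]
whenever $F'\subset F$ is compact and $\capa(F\setminus F',\Omega)<\delta$.
\end{proposition}

\begin{proof}
If $K$ is pluripolar, take $F=\emptyset$. Otherwise we use the notation $h,\mu,v_A,I(A)$ of Subsection \ref{subma}. Let $0<r<\dist(K,\partial B)$.

\medskip
\noindent\textbf{Step 1: the iteration.} Define
\[
A_0=K,\qquad A_{j+1}=\{x\in K:\ v_{A_j}*\rho_r(x)\le-\tfrac14\}.
\]
These sets are compact, and they decrease by induction and \eqref{order}. Let $F=F(r)$ be their intersection. By \eqref{order} and \eqref{blocki}, the functions $v_{A_j}$ increase and converge to $v_F$ in $L^1(B)$. Hence $v_{A_j}*\rho_r\uparrow v_F*\rho_r$ on $K$, and
\begin{equation}\label{fixma}
F=\{x\in K:\ v_F*\rho_r(x)\le-\tfrac14\}.
\end{equation}
Thus $v_F$ solves the second problem in \eqref{threshold}.

\medskip
\noindent\textbf{Step 2: little mass is lost.} We claim that
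\begin{equation}\label{massma}
\mu(K\setminus F)\to0\qquad\text{as }r\to0 .
\end{equation}
Let $\sigma>0$ and let $m$ be given by Proposition \ref{pieces}. Fix an integer $M\ge\mu(K)/m$. It does not depend on $r$. We may assume that $\mu(K\setminus F)>0$.

We cut $K\setminus F$ into $M$ pieces of equal mass, respecting the order of removal. Take a Borel injection $\theta_0:K\to[0,1)$, and define $\theta=j+\theta_0$ on $A_j\setminus A_{j+1}$. Since $\mu$ has no atoms, the function $t\mapsto\mu(\{\theta<t\})$ is continuous. So there are $0=t_0<t_1<\dots<t_M=\infty$ such that each of the sets
\[
D_i=\{x\in K\setminus F:\ t_{i-1}\le\theta(x)<t_i\}
\]
has measure $\mu(K\setminus F)/M\le m$. Put $E_i=K\setminus(D_1\cup\dots\cup D_i)$, so that $E_0=K$ and $E_M=F$.

Let $x\in D_i$, and let $j$ be such that $x\in A_j\setminus A_{j+1}$. Then $j\le\theta(x)<t_i$, so $E_i\subset A_j$. By \eqref{order}, $v_{E_i}\ge v_{A_j}$. Since $x\notin A_{j+1}$, we conclude that
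\begin{equation}\label{removed}
v_{E_i}*\rho_r>-\tfrac14\qquad\text{on }D_i .
\end{equation}

Now apply \eqref{young} with $u=v_{E_{i-1}}$ and $v=v_{E_i}$. Its left-hand side equals $I(E_{i-1})-\int_{D_i}(-v_{E_{i-1}})\dd\mu$. Using \eqref{order} as well, we get
\[
\frac n{n+1}\big(I(E_{i-1})-I(E_i)\big)\le\int_{D_i}(-v_{E_{i-1}})\dd\mu\le\int_{D_i}(-v_{E_i})\dd\mu+I(D_i).
\]
By \eqref{removed}, $-v_{E_i}\le\frac14+(v_{E_i}*\rho_r-v_{E_i})$ on $D_i$. The term in parentheses is nonnegative on all of $K$, so
\[
\int_{D_i}(-v_{E_i})\dd\mu\le\frac14\,\mu(D_i)+\omega(r).
\]
Summing over $i$ and using Proposition \ref{pieces}, we obtain
\[
\frac n{n+1}\big(I(K)-I(F)\big)\le\frac14\,\mu(K\setminus F)+M\omega(r)+\sigma .
\]
On the other hand, $I(K)-I(F)\ge\mu(K)-\mu(F)$ and $\frac n{n+1}\ge\frac12$. Therefore
\[
\mu(K\setminus F)\le4M\omega(r)+4\sigma .
\]
Letting $r\to0$ by Lemma \ref{modulus}, and then $\sigma\to0$, proves \eqref{massma}.

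\medskip
\noindent\textbf{Step 3: little capacity is lost.} The compact set $\{x\in K: h(x)\ge-\frac14\}$ is pluripolar by (P3). By (P2) it lies in an open set $G\subset\Omega$ with $\capa(G,\Omega)<\eps$. The continuous functions $h*\rho_t$ decrease to $h$, and $h<-\frac14$ on the compact set $K\setminus G$. Hence there are $t\in(0,\dist(K,\partial B))$ and $\gamma>0$ with $h*\rho_t\le-\frac14-\gamma$ on $K\setminus G$. By \eqref{order}, $v_F\le h-v_{K\setminus F}$. So, for $r<t$, \eqref{blocki} gives
\[
v_F*\rho_r\le v_F*\rho_t\le-\frac14-\gamma+C_B\|\rho_t\|_{L^\infty}\,\mu(K\setminus F)^{1/n}\qquad\text{on }K\setminus G .
\]
By \eqref{massma}, the right-hand side is at most $-\frac14$ for small $r$. We fix such an $r$. Then $K\setminus F\subset G$ by \eqref{fixma}, and so $\capa(K\setminus F,\Omega)<\eps$.

\medskip
\noindent\textbf{Step 4: stability.} The measure $(dd^cv_F)^n=\mu_F$ is carried by $F$, and $h_{F,B}=-1\le v_F$ q.e.\ on $F$. By (P1) and (P4), $h_{F,B}\le v_F$ in $B$.

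Let $F'\subset F$ be compact. The function $h_{F',B}+h_{F\setminus F',\Omega}$ is psh and nonpositive in $B$, and it is at most $-1$ q.e.\ on $F$. By (P3),
\[
h_{F',B}\le h_{F,B}-h_{F\setminus F',\Omega}\le v_F-h_{F\setminus F',\Omega}\qquad\text{in }B .
\]
We convolve with $\rho_r$ and use \eqref{fixma}, (P3) and \eqref{blocki}. At every point of $F$ we get
\[
h_{F',B}\le h_{F',B}*\rho_r\le-\frac14+C_\Omega\|\rho_r\|_{L^\infty}\,\capa(F\setminus F',\Omega)^{1/n}.
\]
The proposition follows with $\delta=(8C_\Omega\|\rho_r\|_{L^\infty})^{-n}$.
\end{proof}

\subsection{Regular subsets: Proof of Theorem \ref{main} and Corollary \ref{cormain}}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Let $B_1,B_2,\dots$ be an enumeration of the open balls in $\Omega$ with rational centre and rational radius. Let $B_k'$ be the concentric open ball of half the radius.

Set $K_0=K$. For $k\ge1$, apply Proposition \ref{keyma} to the ball $B_k$ and the compact set $K_{k-1}\cap\overline{B_k'}$, with
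\[
\eps_k=2^{-k}\min\{\eps,\delta_1,\dots,\delta_{k-1}\}
\]
in place of $\eps$. Call the resulting set $F_k$ and the resulting number $\delta_k$, and define
\[
K_k=(K_{k-1}\setminus B_k')\cup F_k .
\]
Then $K_k\subset K_{k-1}$ is compact and $\capa(K_{k-1}\setminus K_k,\Omega)<\eps_k$. Moreover $K_k\cap B_k'\subset F_k\subset K_k$.

Let $F=\bigcap_kK_k$. By subadditivity, $\capa(K\setminus F,\Omega)<\eps$ and $\capa(F_k\setminus F,\Omega)<\delta_k$ for every $k$. Hence Proposition \ref{keyma}, with $F'=F\cap F_k$, gives
\begin{equation}\label{all}
h_{F\cap F_k,B_k}\le-\frac18\qquad\text{on }F\cap B_k',\ \text{ for every }k .
\end{equation}

We deduce the following property.
\begin{itemize}
\item[(R)] If $x\in F$, $u$ is psh in a neighbourhood $O$ of $x$, and $u\le0$ q.e.\ on $F\cap O$, then $u(x)\le0$.
\end{itemize}
Suppose that $a=u(x)>0$. By upper semicontinuity there is $k$ such that $x\in B_k'$, $B_k\subset O$ and $u<\frac98a$ on $B_k$. The function $\frac{8u}{9a}-1$ is psh and negative in $B_k$, and it is at most $-1$ q.e.\ on $F\cap F_k$. By (P3) it lies below $h_{F\cap F_k,B_k}$. Its value at $x$ is $-\frac19$, which contradicts \eqref{all}. This proves (R).

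Now let $x\in F$ and $R>0$, and put $E=F\cap\overline{B_R(x)}$. Applying (R) to $u\equiv1$ shows that $E$ is not pluripolar. Hence $V_E^*$ is a nonnegative psh function which vanishes q.e.\ on $E$ \cite[Chapter 5]{Kl}. By (R), $V_E^*(x)=0$. Thus $F$ is locally regular.

Finally, let $K\subset\C^n$ be compact and not pluripolar. Take for $\Omega$ a ball containing $K$, and choose $0<\eps<\capa(K,\Omega)$. Then $F$ is nonempty and regular, so $V_F$ is continuous.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cormain}}]
(i) Choose locally regular compact sets $F^{(j)}\subset K$ with $\capa(K\setminus F^{(j)},\Omega)<1/j$. A finite union of locally regular compact sets is locally regular, so we may assume that the sequence increases. The Borel set $K\setminus\bigcup_jF^{(j)}$ has capacity zero, and it is pluripolar by (P2).

(ii) The supremum is at most $\capa(E,\Omega)$ by the definition of the capacity. Conversely, let $K\subset E$ be compact, let $\eps>0$, and let $F$ be the set constructed in the proof of Theorem \ref{main}. Property (R), applied to $h_{F,\Omega}+1$, shows that $h_{F,\Omega}=-1$ at every point of $F$. This implies that $h_{F,\Omega}$ is continuous on $\overline\Omega$ \cite[Section 4.5]{Kl}. By (P3), its Monge--Amp\`ere measure is supported in $F\subset E$ and has mass
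\[
\capa(F,\Omega)\ge\capa(K,\Omega)-\eps .
\]
The inner regularity of the capacity concludes the proof.
\end{proof}

\end{document}
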